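\documentclass{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fF}{\mathfrak{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Computing automorphic $L$-series]{Computing automorphic $L$-series
on $\GL(n)$ in average polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first $X$ Dirichlet coefficients of the $L$-function of a fixed cusp form
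on $\GL(n)$ over $\Q$ are computed in time $X(\log X)^{O(1)}$, for every $n$.
The algorithm is deterministic and unconditional, and the form may have any
level and any archimedean type.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $n\ge 2$, let $\A$ be the ring of adeles of $\Q$, let $\Pi$ be a cuspidal
automorphic representation of $\GL_n(\A)$, and let
\[
L(s,\Pi)=\sum_{m=1}^{\infty}\frac{\lambda(m)}{m^s}
\]
be its standard $L$-function. After a twist by a power of $|\det|$, we may
assume that the central character of $\Pi$ has finite order. We give an
algorithm that tabulates the coefficients $\lambda(m)$ in essentially the time
needed to write them down.

\begin{theorem}\label{main thm}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_n(\A)$ whose central
character has finite order. There is a deterministic algorithm which, given
$X\ge 2$ and $0<\epsilon<1/2$, computes $\lambda(m)$ to within $\epsilon$ for
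all $m\le X$ in at most
\[
A_1 X\log^{A_2}(X/\epsilon)
\]
bit operations. Here $A_2$ depends only on $n$, and $A_1$ only on $\Pi$.
\end{theorem}

The average cost of a Hecke eigenvalue $\lambda(p)$, over the primes $p\le X$,
is therefore polynomial in $\log p$ and in the number of digits requested.
Harvey \cite{harvey1,harvey2} proved that zeta functions of curves, and then of
all arithmetic schemes, can be computed in average polynomial time in this
sense. His method needs equations for a variety, and for a general Maass form
no variety is expected to exist. Theorem~\ref{main thm} is the automorphic
counterpart of his result. It supplies the coefficients that methods for
evaluating $L$-functions, such as \cite{booker}, take as input.

For $n=2$ the theorem is essentially known. The coefficients are a discrete
Fourier transform of the values of the form on a low horocycle, as in the
method of Hejhal \cite{hejhal}, and Booker, Str\"ombergsson and Venkatesh
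\cite{bsv} treat the computation of Maass forms to high precision. A single
coefficient can be found in time $m^{7/8+o(1)}$ \cite{vishe}, and for
holomorphic forms of level one $\lambda(p)$ can be found in time polynomial in
$\log p$ \cite{ec}.

For each $n\ge 3$ we know of no earlier quasi-linear algorithm that applies to
a general $\Pi$. Computations in cohomology, such as \cite{agg,agm}, run through
the roughly $p^{n-1}$ cosets of a Hecke operator, which amounts to
$X^{n+o(1)}$ cosets for all $p\le X$. Theorem~\ref{main thm} improves on this
count even at a single prime. Coefficients of Maass forms on $\GL(3)$ and
$\GL(4)$ have been found by solving systems of equations that come from
functional equations \cite{bian,fkl}, without a proof of convergence.

The theorem also applies to any form that is known to transfer to a cusp form
on $\GL(n)$. Examples are the spinor $L$-functions of degree two Siegel cuspidal
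eigenforms of level one that are not Saito--Kurokawa lifts \cite{pss}, and, by
Arthur's classification, those of paramodular newforms of general type
\cite{schmidt}. For a fixed paramodular form, the lattice method of
\cite[\S 3]{alrtv} obtains the first $X$ coefficients using $O(X^4/\log X)$
isometry tests.

No oracle for $\Pi$ is assumed. The algorithm depends on $\Pi$ through a finite
list of numbers: the conductor, rational approximations to one Laplace
eigenvalue and to finitely many Hecke eigenvalues, and a lower bound for the
working precision. We do not estimate the size of this list, or of $A_1$, in
terms of the conductor.

The idea of the proof is as follows. The eigenvalue $\lambda(m)$ is a smoothly
weighted count of the integer $n\times n$ matrices of determinant $m$, with
entries of size about $X^{1/n}$. There are about $X^n$ matrices in all, but only
about $X$ choices for the first column $v$. For fixed $v$, the determinant
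depends only on the other columns modulo $v$, and these form an
$(n-1)\times(n-1)$ matrix $Z$. After Poisson summation, $v$ and $Z$ interact
only through a phase $\exp(2\pi i\,\theta_v\cdot u)$, where $u$ may be taken to
be one column of $Z$. This column again has about $X$ possible values, so a
nonuniform fast Fourier transform performs the sum over $v$ for all $u$ at once.
What is left is a count of the same kind in one dimension fewer, with an
arbitrary weight on its first column. We allow such a weight from the start,
and use induction.

The fast evaluation of exponential sums that we use goes back to Odlyzko and
Sch\"onhage \cite{os} and to Dutt and Rokhlin \cite{dr}. The technique of turning
the dependence on an arithmetic parameter into an exponential sum with rational
frequencies, and then evaluating at all values of the parameter together, was
used by Hiary \cite{hiary} for quadratic Dirichlet $L$-functions. We apply it
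once in each of the dimensions $n-1,\ldots,1$.

It is also necessary to construct the smooth weight to high precision. We do
this by the Rayleigh--Ritz method, using Hecke operators to separate $\Pi$ from
the continuous spectrum. Hecke operators are used for this purpose in
\cite{lv,bsv,blzz}.

Section~\ref{main sum} expresses $\lambda(m)$ as a sum over matrices, and
Section~\ref{weights} describes the class of weights. Section~\ref{column}
gives the inductive step, and Section~\ref{test} constructs the weight attached
to $\Pi$. The running time is bounded in Section~\ref{proof}.
Section~\ref{extensions} discusses extensions, and the auxiliary lemmas are
proved in Section~\ref{lemmas}.

\section{The main sum}\label{main sum}

We write $e(x)=\exp(2\pi i x)$. For vectors and matrices, $|Y|$ is the largest
modulus of an entry and $\nu\cdot Y$ is the entrywise dot product. Euclidean,
$L^2$ and operator norms are written $\|\cdot\|$.

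Let $N$ be the conductor of $\Pi$ and let $G=\SL_n(\R)$. Say that a matrix
satisfies $(*)$ if its last row is congruent to $(0,\ldots,0,1)$ modulo $N$. Put
\[
\cS(m):=\{M\in\Mat_n(\Z):\det M=m,\ M\text{ satisfies }(*)\},\qquad
\Gamma:=\cS(1),
\]
and let $\cK$ be the subgroup of $\GL_n(\widehat\Z)$ defined by $(*)$. Since
$\det\cK=\widehat\Z^\times$, strong approximation identifies
$\cH:=L^2(\Gamma\backslash G)$ with the $\cK$-fixed vectors in
$L^2(\GL_n(\Q)\R_{>0}\backslash\GL_n(\A))$. Let $\cH_\Pi\subset\cH$ be the
subspace coming from $\Pi$. The $\cK$-fixed vectors in the finite part of $\Pi$
form a line \cite{jpss}, so $\cH_\Pi$ is a copy of $\Pi_\infty$.

The Hecke operators on $\cH$ are
\[
T_m\psi(g):=\sum_{M\in\Gamma\backslash\cS(m)}\psi(m^{-1/n}Mg).
\]
Counting Hermite normal forms gives
$\|T_m\|\le\#(\Gamma\backslash\cS(m))\ll_N m^{2n}$. On $\cH_\Pi$, the operator
$T_m$ is the scalar
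\begin{equation}\label{tau}
\tau_m:=m^{(n-1)/2}\,\overline{\lambda(m)}.
\end{equation}
To see this, let $\beta_p$ be the matrix coefficient of a unit newvector of
$\Pi_p$, and give $\cK_p$ volume $1$. Then
\[
\int_{h\in\Mat_n(\Z_p)\text{ satisfying }(*)}
\beta_p(h)\,|\det h|_p^{s+(n-1)/2}\,dh=L(s,\Pi_p).
\]
This is \cite[Lemma 6.10]{gj} if $p\nmid N$, and \cite[Theorem 1.2]{humphries}
if $p\mid N$. (The test function in \cite{humphries} is a sum of translates of
ours by scalar units, all of which contribute equally.) So right convolution
with the characteristic function of the set of $h\in\Mat_n(\widehat\Z)$ that
satisfy $(*)$ and $\det h\in m\widehat\Z^\times$ acts on $\cH_\Pi$ by
$m^{(n-1)/2}\lambda(m)$. The adjoint of this operator is $T_m$.

Let $\eta\ge0$ be a smooth function that equals $1$ on $[2^{-n},1]$ and vanishes
outside $[2^{-n-1},2]$; it is specified in the next section. For
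$F\in C_c^\infty(G)$, define
\[
F^\sharp(Y):=\eta(\det Y)\,F\big((\det Y)^{-1/n}Y\big),\qquad
P_F(g):=\sum_{\gamma\in\Gamma}F(\gamma g),
\]
where $Y\in\Mat_n(\R)$ and $g\in G$. We normalize Haar measure on $G$ by
\begin{equation}\label{haar}
\int_G F(g)\,dg=\int_{\Mat_n(\R)}F^\sharp(Y)\,dY.
\end{equation}
Functions on $\Mat_n(\R)$ are regarded as functions on $G$ by restriction.

Our main sum is $\Theta(m):=\langle T_mP_F,P_F\rangle$. If $B$ is the power of
two with $(B/2)^n<m\le B^n$, then unfolding gives
\begin{equation}\label{Theta}
\Theta(m)=\sum_{M\in\cS(m)}W^\sharp(M/B),\qquad
W(Y):=\int_G F(Yg)\overline{F(g)}\,dg.
\end{equation}
Suppose that $\psi=P_F$ is nonzero, and write $\psi=\psi_1+\psi_2$ with
$\psi_1\in\cH_\Pi$. Then
$\Theta(m)-\tau_m\Theta(1)=\langle(T_m-\tau_m)\psi_2,\psi\rangle$, and so
\begin{equation}\label{ratio}
\left|\frac{\Theta(m)}{\Theta(1)}-\tau_m\right|
\ll_N m^{2n}\,\frac{\|\psi_2\|}{\|\psi\|}.
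\end{equation}
Two tasks remain. We must find $F$ for which $P_F$ is very close to $\cH_\Pi$,
and we must evaluate \eqref{Theta} for all $m\le X$.

\section{Weights and exponential sums}\label{weights}

Let $J$ be a large integer, which will eventually be about
$\log_2(X/\epsilon)$. We call a quantity \emph{polynomial} if it is at most
$J^{O(1)}$. We are free to increase $J$, so we assume that it exceeds any given
constant. In particular, every polynomial quantity is at most $2^J$. Bit
operations are counted on a random access machine with logarithmic cost.

A smooth function $F$ on $\R^d$ is \emph{regular}, with constant $C$, if it
vanishes for $|y|>J^C$ and
\begin{equation}\label{regular}
|\partial^\alpha F(y)|\le (J+j)^{C(j+1)}
\qquad\text{for all $j\ge0$, all $\alpha$ of order $j$, and all $y$.}
\end{equation}
A \emph{weight} is a regular function together with a procedure that evaluates
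it to within $2^{-b}$, at any rational point of $b$ bits, in $(J+b)^C$
operations. Both properties persist when $J$ is increased. The constant $C$
will always be independent of $J$.

Let $\xi(t)=e^{-1/t}$ for $t>0$ and $\xi(t)=0$ otherwise. The function
\[
\chi(t):=\frac{\xi(1/4-t^2)}{\xi(1/4-t^2)+\xi(t^2-1/16)}
\]
is in the Gevrey class of order $2$, that is, $|\chi^{(j)}|\le c^{j+1}j!^2$. So
it is a weight. For a vector or matrix $y$ we put $\chi(y):=\prod_i\chi(y_i)$.
This equals $1$ for $|y|\le1/4$ and vanishes for $|y|\ge1/2$. We take
$\eta(t):=\chi(t/4)(1-\chi(2^{n-1}t))$ for $t>0$, and $\eta(t):=0$ for $t\le0$.

By the rules of Leibniz and Fa\`a di Bruno, the following operations preserve
regularity, with a new value of $C$:
\begin{itemize}
\item products, derivatives, and linear combinations of polynomial length with
polynomially bounded coefficients;
\item multiplication by a coordinate, or by $e(\nu\cdot y)$ with $|\nu|$
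polynomial;
\item affine substitutions with polynomially bounded coefficients, provided the
new support has polynomial radius;
\item the map $F\mapsto F^\sharp$.
\end{itemize}
For the last item, note that $(\det Y)^{-1/n}Y$ is holomorphic and polynomially
bounded on a complex ball of radius $J^{-O(1)}$ about each point of the support,
and apply Cauchy's estimates. The same operations preserve weights when the
coefficients involved can be computed in polynomial time. Derivatives are
evaluated by difference quotients.

Write $\widehat F(\omega)=\int F(y)e(-\omega\cdot y)\,dy$. By
Lemma~\ref{fourier lemma} in Section~\ref{lemmas}, for a regular $F$ on $\R^d$
and any fixed $A$ there is a polynomial $H$ such that
\begin{equation}\label{decay}
|\widehat F(\omega)|\le 2^{-AJ}|\omega|^{-d-3}\qquad\text{for }|\omega|\ge H.
\end{equation}
If $F$ is a weight, the lemma also computes $\widehat F(\omega)$ to within
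$2^{-AJ}$ in polynomial time. Taking $\omega=0$ and using \eqref{haar}, we can
integrate a weight over $G$ at the same cost.

Finally, we need to evaluate exponential sums
\begin{equation}\label{exp sum}
\sum_{p=1}^{P}a_p\,e(\theta_p\cdot u),\qquad u\in\Z^d,\quad |u_i|\le U_i.
\end{equation}
The nonuniform fast Fourier transform does this for all $u$ in
$(P+U_1\cdots U_d)J^{O(1)}$ operations. Lemma~\ref{nufft lemma} gives the precise
statement.

\section{Removing a column}\label{column}

The following theorem is the main step. It does not involve automorphic forms.
We write $e_1$ for the first standard basis vector.

\begin{theorem}\label{det thm}
Fix $d\ge1$, $C$ and $A$. Let $D=\diag(B_1,\ldots,B_d)$, where the $B_i\ge1$ are
powers of two, and suppose that $V:=\det D\le2^{CJ}$. Let $F$ be a weight on
$\Mat_d(\R)$, with constant $C$, that vanishes for $|Y|>1$. Let $f(v)$, for
$v\in\Z^d$ with $|D^{-1}v|\le1$, be any table of Gaussian rationals of at most
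$J^C$ bits with $|f(v)|\le2^{CJ}$. Then the sums
\begin{equation}\label{h def}
h(m):=\sum_{\substack{M\in\Mat_d(\Z)\\ \det M=m}}f(Me_1)\,F(D^{-1}M),
\qquad 0<|m|\le d!\,V,
\end{equation}
can all be computed to within $2^{-AJ}$ in $VJ^{O(1)}$ bit operations. The
implied constant depends only on $d$, $C$ and $A$.
\end{theorem}

Note that $h(m)=0$ for $|m|>d!\,V$. In this section we take $d\ge2$ and reduce
\eqref{h def} to sums of the same form in dimension $d-1$. The cost is counted
in Section~\ref{proof}. Implied constants in $\ll$ depend only on $d$.

Fix a first column $v\ne0$ with $|D^{-1}v|\le1$. Write $v=rv_0$ with $r\ge1$ and
$v_0$ primitive, and put $x:=D^{-1}v_0$. Then
\[
r\le V,\qquad 1/V\le\|x\|\le\sqrt d/r.
\]
The orthogonal projection of $D^{-1}\Z^d$ to $x^\perp$ is a lattice of rank
$d-1$ and covolume $(V\|x\|)^{-1}$. It is generated by vectors of length at most
$1$, because every $B_i\ge1$. The LLL algorithm \cite{lll} therefore finds in
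polynomial time a basis $y_1,\ldots,y_{d-1}$ with
\begin{equation}\label{reduced}
\|y_i\|\ll1,\qquad \prod_i\|y_i\|\asymp\frac1{V\|x\|},\qquad
\Big\|\sum_i s_iy_i\Big\|\gg\max_i|s_i|\,\|y_i\|\quad(s\in\R^{d-1}).
\end{equation}
The third estimate follows from the second, which says that the orthogonality
defect is bounded. Lift the $y_i$ to vectors $b_i\in\Z^d$, so that
\[
D^{-1}b_i=\theta_ix+y_i,\qquad\theta_i\in\Q.
\]
Changing the signs of $y_1$, $b_1$ and $\theta_1$ if necessary, we arrange that
$\det[v_0\,|\,b_1\,|\cdots|\,b_{d-1}]=1$. Let $b$ and $y$ be the
$d\times(d-1)$ matrices with columns $b_i$ and $y_i$, and let
$\theta_v:=(\theta_i)\in\Q^{d-1}$.

Every integer matrix with first column $v$ can be written uniquely as
\[
M=[\,v\,|\,v_0j^{\mathsf T}+bZ\,],\qquad j\in\Z^{d-1},\quad Z\in\Mat_{d-1}(\Z).
\]
In these coordinates,
\begin{equation}\label{coordinates}
\det M=r\det Z,\qquad
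D^{-1}M=[\,rx\,|\,x(j+Z^{\mathsf T}\theta_v)^{\mathsf T}+yZ\,].
\end{equation}

Next we rescale. Let $\rho$ and $B_i'$ be the integral powers of two with
\[
\|x\|\le\rho<2\|x\|,\qquad c/\|y_i\|\le B_i'<2c/\|y_i\|,
\]
and put $D':=\diag(B_1',\ldots,B_{d-1}')$. By \eqref{reduced}, we can choose the
constant $c=c(d)$ so large that all $B_i'\ge1$, and that $\|yD's\|\le\sqrt d$
implies $|s|\le1/4$. Also by \eqref{reduced},
\begin{equation}\label{volume}
\det D'\ll V\|x\|\ll V/r.
\end{equation}
We call the pair $(r,D')$ the \emph{type} of $v$. Define
\[
F_v(s,S):=F\big([\,rx\,|\,\rho^{-1}xs^{\mathsf T}+yD'S\,]\big),\qquad
s\in\R^{d-1},\quad S\in\Mat_{d-1}(\R).
\]
The columns of $y$ are orthogonal to $x$. Hence $F_v$ vanishes unless
$|s|\le2\sqrt d$ and $|S|\le1/4$. The entries of $\rho^{-1}x$ and $yD'$ are
bounded, so $F_v$ is a weight, with a constant that does not depend on $v$. By
\eqref{coordinates},
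\begin{equation}\label{Fv}
F(D^{-1}M)=F_v\big(\rho(j+Z^{\mathsf T}\theta_v),\,D'^{-1}Z\big).
\end{equation}

We now sum over $j$. In view of the supports of $F_v$ and $\chi$, for all
$t\in\R^{d-1}$ and all $S$ we have
\[
\sum_jF_v(\rho(j+t),S)=\chi(S)\sum_j\sum_{U\in\Mat_{d-1}(\Z)}F_v(\rho(j+t),S+U).
\]
By Poisson summation in $(j,U)$, this equals
\begin{equation}\label{poisson}
\chi(S)\sum_{k\in\Z^{d-1}}\sum_{\nu\in\Mat_{d-1}(\Z)}
c_v(k,\nu)\,e(k\cdot t+\nu\cdot S),\qquad
c_v(k,\nu):=\rho^{1-d}\widehat{F_v}(k/\rho,\nu).
\end{equation}
Let $A'$ be a constant to be chosen. Let $H$ be given by \eqref{decay} for the
functions $F_v$ and the exponent $A'$, and put $K:=2dH$. Since
$1/V\le\rho<2\sqrt d$, the terms of \eqref{poisson} with $\max(|k|,|\nu|)>K$
contribute $\ll V^{d-1}2^{-A'J}$. Each of the remaining coefficients is at most
$2^{O(J)}$, and can be computed to any accuracy $2^{-O(J)}$ in polynomial time.

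Put $t=Z^{\mathsf T}\theta_v$ and $S=D'^{-1}Z$, so that
$k\cdot t=\theta_v\cdot Zk$. Multiply by $f(v)$, sum over $Z$ and $v$, and group
the $v$ by type. There are $\ll V^d$ pairs $(v,Z)$ with $\chi(D'^{-1}Z)\ne0$. We
obtain
\begin{equation}\label{reduction}
h(m)=\sum_{\substack{(r,D')\\ r\mid m}}\ \sum_{|k|,|\nu|\le K}\
\sum_{\det Z=m/r}\Phi(Zk)\,\chi(D'^{-1}Z)\,e(\nu\cdot D'^{-1}Z)+\mathcal R(m),
\end{equation}
where $\mathcal R(m)\ll2^{CJ}V^{2d-1}2^{-A'J}$ and
\begin{equation}\label{Phi}
\Phi(u)=\Phi_{r,D',k,\nu}(u):=\sum_{v\text{ of type }(r,D')}
f(v)\,c_v(k,\nu)\,e(\theta_v\cdot u).
\end{equation}
We choose $A'=A+2dC+1$, so that $|\mathcal R(m)|\le2^{-AJ-1}$.

It remains to make $Zk$ a multiple of the first column. By Euclid's algorithm we
can write $k=\ell\gamma e_1$, with $\ell\in\Z$ and $\gamma\in\SL_{d-1}(\Z)$ of
polynomial size. (If $d=2$ or $k=0$, take $\gamma$ to be the identity.) Let
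$Q\ge d|\gamma|$ be a power of two of polynomial size, and define
\[
f'(u):=\Phi(\ell u),\qquad
F'(S):=\chi(QS\gamma^{-1})\,e(\nu\cdot QS\gamma^{-1}).
\]
Then $F'$ is a weight that vanishes for $|S|>1$. The substitution $Z'=Z\gamma$
turns the innermost sum in \eqref{reduction} into
\begin{equation}\label{smaller}
\sum_{\substack{Z'\in\Mat_{d-1}(\Z)\\ \det Z'=m/r}}
f'(Z'e_1)\,F'\big((QD')^{-1}Z'\big).
\end{equation}
This is a sum of the form \eqref{h def} in dimension $d-1$, with $QD'$ in place
of $D$. Its table $f'$ is an exponential sum of the form \eqref{exp sum}.

\section{The test function}\label{test}

We return to $\Pi$. Let $E_{ij}$ be the matrix units, let $X_{ij}$ be the
left-invariant vector field on $G$ defined by $E_{ij}-\delta_{ij}I/n$, and put
$\Delta:=-\sum_{i,j}X_{ij}^2$. This is the Laplacian of a left-invariant metric
on $G$. It is self-adjoint on $\cH$ and commutes with the $T_m$. It is a linear
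combination of the Casimir operators of $G$ and $\SO(n)$, so it acts by a scalar
on each $\SO(n)$-isotypic subspace of $\cH_\Pi$. Fix a unit vector $\varphi$ in
one of these subspaces, and write $\Delta\varphi=\mu\varphi$. Let $\cE$ be the
$\mu$-eigenspace of $\Delta$ in $\cH_\Pi$, and let $\psi^\perp$ denote the
component of $\psi\in\cH$ orthogonal to $\cE$.

Lemma~\ref{gap lemma} provides a finite set $\cM$ of positive integers, and
Gaussian rationals $z$ and $z_m$, for which the quadratic form
\begin{equation}\label{q def}
q(\psi):=\|(\Delta-z)\psi\|^2+\sum_{m\in\cM}\|(T_m-z_m)\psi\|^2
\end{equation}
satisfies
\begin{equation}\label{gap}
q(\psi)\ge t_0\|\psi\|^2+\kappa\|\psi^\perp\|^2,
\qquad\text{with equality for }\psi\in\cE.
\end{equation}
Here $0\le t_0<1$ and $\kappa>0$ are constants, and $\psi$ is any vector in the
domain of $\Delta$. The data $N$, $\cM$, $z$, $z_m$ are built into the
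algorithm. From now on $J\ge J_0(\Pi)$, where $J_0$ is so large that every
constant depending on $\Pi$ is at most $J$. Constants implied by $\ll$ and by
$O(2^{-AJ})$ may then depend on $\Pi$, but exponents of $J$ do not.

We minimize $q$ over a space of polynomial dimension. Fix an integer $A\ge1$.
For an integer $R$, and for $\nu\in\Mat_n(\Z)$ with $|\nu|\le R^2$, put
\begin{equation}\label{trial}
F_\nu(Y):=\chi(Y/R)\,e(\nu\cdot Y/R),\qquad
\psi_c:=\sum_{|\nu|\le R^2}c_\nu P_{F_\nu}.
\end{equation}
By Lemma~\ref{approx lemma}, we can take $R$ to be a power of $J$, with exponent
depending only on $n$ and $A$, in such a way that some vector $c^0$ of
polynomial norm satisfies
\begin{equation}\label{approx}
\|\psi_{c^0}-\varphi\|+\|\Delta(\psi_{c^0}-\varphi)\|\le2^{-AJ}.
\end{equation}

Define Hermitian matrices $\mathsf N$ and $\mathsf Q$ by
$\|\psi_c\|^2=c^*\mathsf Nc$ and $q(\psi_c)=c^*\mathsf Qc$. Their entries can be
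computed to any accuracy $2^{-O(J)}$ in polynomial time. Indeed,
\[
\Delta P_F=P_{\Delta F},\qquad T_mP_F=P_{F^{(m)}},\qquad
F^{(m)}(Y):=\sum_{M\in\cS(m)/\Gamma}F(m^{-1/n}MY).
\]
If $F$ is a weight then so are $\Delta F$ and $F^{(m)}$, for $m\in\cM$. And for
weights $F$ and $F'$,
\[
\langle P_F,P_{F'}\rangle=\sum_{\gamma\in\Gamma}\int_GF(\gamma g)\overline{F'(g)}\,dg,
\]
where only those $\gamma$ with $|\gamma|$ polynomial contribute.

Put $\delta:=2^{-(A+1)J}$. Compute Hermitian matrices $\widetilde{\mathsf N}$
and $\widetilde{\mathsf Q}$ over $\Q(i)$ that are within $\delta/6$ of
$\mathsf N$ and $\mathsf Q$ in operator norm. For $0\le t\le2$, the matrix
$\mathsf M(t):=\widetilde{\mathsf Q}+\delta I-t\widetilde{\mathsf N}$ satisfies
\begin{equation}\label{pencil}
\tfrac12\delta\|c\|^2\le
c^*\mathsf M(t)c-\big(q(\psi_c)-t\|\psi_c\|^2\big)\le\tfrac32\delta\|c\|^2.
\end{equation}
Thus $\mathsf M(0)$ is positive definite. On the other hand, \eqref{gap} and
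\eqref{approx} give
\[
q(\psi_{c^0})=t_0+O(2^{-AJ}),\qquad\|\psi_{c^0}\|^2=1+O(2^{-AJ}),
\]
and we have $\delta\|c^0\|^2\le2^{-AJ}$. So there is a number
$t_1=t_0+O(2^{-AJ})$, less than $2$, such that $\mathsf M(t)$ is not positive
definite for any $t\in[t_1,2]$.

For rational $t$, exact Gaussian elimination decides in polynomial time whether
$\mathsf M(t)$ is positive definite. If it is not, the elimination produces a
vector $c\ne0$ with $c^*\mathsf M(t)c\le0$. After $O(J)$ bisections of $[0,2]$
we therefore have such a vector for some $t\le t_1+2^{-AJ}$. Scale it so that
$1/2\le|c|\le1$. By \eqref{pencil},
\[
q(\psi_c)+\delta/8\le t\|\psi_c\|^2.
\]
We compare this with \eqref{gap}. The conclusion is that in polynomial time we
have found a weight $F=\sum c_\nu F_\nu$ for which $\psi=P_F$ satisfies
\begin{equation}\label{test function}
\|\psi\|^2\ge2^{-(A+2)J},\qquad\|\psi^\perp\|^2\ll2^{-AJ}\|\psi\|^2.
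\end{equation}

\section{Proof of Theorem~\ref{main thm}}\label{proof}

\begin{proof}[Proof of Theorem~\ref{det thm}]
We use induction on $d$. If $d=1$, then $h(m)=f(m)F(m/B_1)$ for $|m|\le B_1$,
and the result is clear.

Let $d\ge2$. There are at most $3^dV$ vectors $v$. For each of them we compute
the type, the vector $\theta_v$, and the coefficients $c_v(k,\nu)$ with
$|k|,|\nu|\le K$. Then we sort the $v$ by type. This takes $VJ^{O(1)}$
operations.

Consider a type $(r,D')$ that occurs, let $P(r,D')$ be the number of $v$ of this
type, and fix $k$ and $\nu$. By \eqref{volume}, $\det(QD')\le(V/r)J^{O(1)}$. So
by \eqref{Phi} and Lemma~\ref{nufft lemma}, the table $f'$ can be computed in
\begin{equation}\label{cost}
\big(P(r,D')+V/r\big)J^{O(1)}
\end{equation}
operations. Its entries are at most $2^{O(J)}$. By the induction hypothesis, the
sums \eqref{smaller} can then be computed for all nonzero values of $\det Z'$
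within the same bound. We add the sum with $\det Z'=m'$ to the entry $h(rm')$,
as in \eqref{reduction}.

The constants attached to these smaller problems were fixed by the choice of
$A'$ in Section~\ref{column}. There are $2^{O(J)}$ such problems, and each
involves $2^{O(J)}$ matrices $Z'$. So it suffices to compute the $c_v(k,\nu)$,
the tables $f'$ and the sums \eqref{smaller} to accuracy $2^{-A''J}$, with a
large enough constant $A''$. Their errors then total at most $2^{-AJ-1}$.

There are polynomially many pairs $(k,\nu)$. For each $r\le V$ there are
$O(J^{d-1})$ possible $D'$, since the $B_i'$ are powers of two with
$1\le B_i'\ll V$. Summing \eqref{cost}, the total cost is at most
\[
\Big(3^dV+\sum_{r\le V}\frac Vr\Big)J^{O(1)}\le VJ^{O(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main thm}]
Let $J=\max(J_0,\lceil\log_2(X/\epsilon)\rceil)$. Construct $F$ as in
Section~\ref{test}, with $A=4n+4$. Since $\cE\subset\cH_\Pi$, it follows from
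\eqref{ratio} and \eqref{test function} that
\begin{equation}\label{final}
\frac{\Theta(m)}{\Theta(1)}=\tau_m+O(2^{-2J})\quad(m\le X),\qquad
\Theta(1)\ge2^{-(4n+6)J}.
\end{equation}

The function $W$ in \eqref{Theta} is a weight. Indeed, on the support of $F$ in
$G$, both $|g|$ and $|g^{-1}|$ are polynomial, and this support has polynomial
measure. This gives the bounds on the support and on the derivatives of $W$. Its
values are computed to $b$ bits by Lemma~\ref{fourier lemma}, with $J+b$ in
place of $J$. Hence $W^\sharp$ is a weight too. Let $Q$ be a power of two, of
polynomial size, such that $W^\sharp$ vanishes for $|Y|>Q$.

Let $w$ be the antidiagonal permutation matrix. The involution
$M\mapsto wM^{\mathsf T}w$ preserves the determinant, and it turns $(*)$ into
the condition $Me_1\equiv e_1\pmod N$. So for $(B/2)^n<m\le B^n$, the sum
$\Theta(m)$ is the sum \eqref{h def} with the following data: $d=n$ and
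$D=QBI$; the weight is $Y\mapsto W^\sharp(QwY^{\mathsf T}w)$; and $f$ is the
indicator function of $v\equiv e_1\pmod N$.

Apply Theorem~\ref{det thm}, with accuracy $2^{-(6n+9)J}$, for each power of two
$B\ge1$ with $(B/2)^n<X$. The total cost is
\[
\sum_B(QB)^nJ^{O(1)}\le XJ^{O(1)}.
\]
By \eqref{final} and the bound $\tau_m\ll2^{2nJ}$, the quotients of the computed
values are $\tau_m+O(2^{-2J})$. Formula \eqref{tau} now gives $\lambda(m)$ with
an error $O(2^{-2J})$. This is less than $\epsilon$ if $J_0$ is large enough.
All the exponents of $J$ that have occurred depend only on $n$.
\end{proof}

\section{Extensions}\label{extensions}

Suppose that the numbers $m^{k/2}\lambda(m)$ are rational integers for some
fixed $k\ge0$, as happens for many cohomological forms. Taking
$\epsilon=X^{-k/2}/3$ and rounding, we obtain these integers exactly, for all
$m\le X$, in time $X(\log X)^{O(1)}$.

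One may ask for the whole Euler factor at every prime $p\le X$ that does not
divide $N$. Let $\sigma_k$ be the $k$-th elementary symmetric function of the
Satake parameters at $p$. Then $\sigma_1=\lambda(p)$, the value $\sigma_n$ is
given by the central character, and
$\sigma_{n-k}=\sigma_n\overline{\sigma_k}$ because $\Pi$ is unitary. So for
$n\le3$, Theorem~\ref{main thm} gives the Euler factors in average polynomial
time. The same holds for $n=4$ when the exterior square lift of $\Pi$ to
$\GL(6)$, constructed by Kim \cite{kim}, is cuspidal, since its $p$-th
coefficient is $\sigma_2$. For general $n$ we can recover $\sigma_k$ from
$\lambda(p),\ldots,\lambda(p^k)$. This takes time
$X^{\lfloor n/2\rfloor+o(1)}$, and we do not know how to do it in quasi-linear
time.

We have not tried to make $A_2$ small, and we have not implemented the
algorithm. Much of the exponent comes from the number of frequencies $(k,\nu)$
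in \eqref{reduction}. It also seems likely that the reduction in
Section~\ref{column} extends to projective modules over the ring of integers of
a number field, but we have not carried this out.

\section{Lemmas}\label{lemmas}

\begin{lemma}\label{fourier lemma}
Let $F$ be regular on $\R^d$ with constant $C$, and fix $A$. There is an integer
$H=J^{O(1)}$, depending only on $d$, $C$, $A$ and $J$, for which \eqref{decay}
holds. If $F$ is a weight, and $\omega$ is a rational point of polynomially many
bits, then $\widehat F(\omega)$ can be computed to within $2^{-AJ}$ in $J^{O(1)}$
operations.
\end{lemma}

\begin{proof}
Let $j=\lceil AJ\rceil+d+3$. Integrating by parts $j$ times, in the direction of
the largest coordinate of $\omega$, gives
\[
|\widehat F(\omega)|\le(2J^C)^d(J+j)^{C(j+1)}|\omega|^{-j}.
\]
This implies \eqref{decay} if $H$ is a large enough power of $J$.

For the second statement, take the $H$ that corresponds to $A+1$. If
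$|\omega|\ge H$, return $0$. Otherwise, Poisson summation gives
\[
(2H)^{-d}\sum_{y\in(2H)^{-1}\Z^d}F(y)e(-\omega\cdot y)
=\sum_{l\in\Z^d}\widehat F(\omega+2Hl).
\]
The left side has polynomially many nonzero terms. On the right side
$|\omega+2Hl|\ge H|l|$, so the terms with $l\ne0$ total $O(2^{-(A+1)J})$.
\end{proof}

The next lemma is standard \cite{os,dr}. We recall the proof by Taylor expansion,
as in \cite{ad}, since we need it for boxes with unequal sides.

\begin{lemma}\label{nufft lemma}
Fix $d$, $C$ and $A$. Suppose that the $a_p$ and $\theta_p$ are given by at most
$J^C$ bits each, that the $U_i$ are positive integers, and that $P$, $|a_p|$ and
$U_1\cdots U_d$ are at most $2^{CJ}$. Then all the sums \eqref{exp sum} can be
computed to within $2^{-AJ}$ in $(P+U_1\cdots U_d)J^{O(1)}$ operations.
\end{lemma}

\begin{proof}
Let $N_i$ be the power of two in $[4U_i,8U_i)$. Write
$N_i\theta_{p,i}=l_{p,i}+\delta_{p,i}$, with $l_{p,i}\in\Z$ and
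$|\delta_{p,i}|\le1/2$. Then $|2\pi\delta_{p,i}u_i/N_i|<1$, so we may replace
each factor $e(\delta_{p,i}u_i/N_i)$ by $O(J)$ terms of its Taylor series. The
sum becomes
\[
\sum_\alpha\prod_i\frac{(2\pi\sqrt{-1}\,u_i/N_i)^{\alpha_i}}{\alpha_i!}
\sum_{l\in\prod_i\Z/N_i\Z}\Big(\sum_{p:\ l_p\equiv l}a_p\delta_p^\alpha\Big)
e\Big(\sum_i\frac{l_iu_i}{N_i}\Big),
\]
where $\alpha$ runs over $O(J^d)$ multi-indices. For each $\alpha$, the sum over
$l$ is one fast Fourier transform of size $N_1\cdots N_d$. Fixed point
arithmetic with $O(J)$ bits is sufficient.
\end{proof}

\begin{lemma}\label{gap lemma}
There are a finite set $\cM$ of positive integers prime to $N$, Gaussian
rationals $z$ and $z_m$, and constants $0\le t_0<1$ and $\kappa>0$, such that
the form \eqref{q def} satisfies \eqref{gap}.
\end{lemma}

\begin{proof}
By the spectral decomposition of Langlands \cite{langlands}, $\cH$ embeds
isometrically and equivariantly in a direct sum of direct integrals of spaces
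$\Ind(\sigma_\nu)^{\cK}$. Here $\sigma$ is a discrete automorphic representation
of a standard Levi subgroup $L$, trivial on the connected split center of
$L(\R)$, and $\nu$ runs over a Euclidean space of unitary twists. This space is
a point when $L=\GL_n$. We decompose further according to the $\SO(n)$-type
$\vartheta$. At the parameter $\mathfrak p=(L,\sigma,\vartheta,\nu)$, the
operator $\Delta$ is a scalar
\[
\mu(\mathfrak p)=\mu_0(\sigma,\vartheta)+\|\nu\|^2.
\]
For $m$ prime to $N$, the operator $T_m$ is a scalar $\tau_m(\mathfrak p)$ that
is continuous in $\nu$.

Only finitely many triples $(L,\sigma,\vartheta)$ occur with
$\mu_0(\sigma,\vartheta)\le\mu+1$. Indeed, $\Delta$ dominates the Laplacian of
$\SO(n)$, which leaves finitely many $\vartheta$. For each of these, $\sigma$
has a vector fixed by the principal congruence subgroup of level $N$, contains
one of finitely many types of a maximal compact subgroup of $L(\R)$, and has
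bounded Casimir eigenvalue. There are finitely many such $\sigma$, because on
each such type the Casimir operator has finite multiplicities and no finite
accumulation point in the discrete spectrum \cite{bg}.

The space $\cE$ corresponds to finitely many isolated parameters. Let
$\mathcal P$ be the set of all other parameters with $\mu(\mathfrak p)\le\mu+1$.
By the previous paragraph, $\mathcal P$ is compact.

We claim that each $\mathfrak p\in\mathcal P$ has $\mu(\mathfrak p)\ne\mu$, or
$\tau_m(\mathfrak p)\ne\tau_m$ for some $m$ prime to $N$. Suppose that
$\tau_m(\mathfrak p)=\tau_m$ for all such $m$. The eigenvalues of the $T_{p^k}$
determine the Satake parameters at $p$, so $\Ind(\sigma_\nu)$ and $\Pi$ have the
same Satake parameters at all $p\nmid N$. By \cite{mw}, those of
$\Ind(\sigma_\nu)$ are the parameters of a representation induced from cuspidal
representations, and this induction is from a proper Levi subgroup unless
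$L=\GL_n$ and $\sigma$ is cuspidal. By \cite[Theorem 4.4]{js}, the Satake
parameters at almost all primes determine the inducing cuspidal representations
up to order. Hence $L=\GL_n$ and $\sigma\cong\Pi$, and $\sigma=\Pi$ by
multiplicity one \cite{shalika}. Since $\mathfrak p$ does not belong to $\cE$,
we get $\mu(\mathfrak p)\ne\mu$, as claimed.

By compactness, there are a finite set $\cM$ and $0<\kappa_0\le1$ such that
\[
|\mu(\mathfrak p)-\mu|^2+\sum_{m\in\cM}|\tau_m(\mathfrak p)-\tau_m|^2\ge\kappa_0^2
\]
on $\mathcal P$. The same bound is trivial when $\mu(\mathfrak p)>\mu+1$. Choose
Gaussian rationals $z$ and $z_m$ with
\[
t_0:=|z-\mu|^2+\sum_{m\in\cM}|z_m-\tau_m|^2\le\kappa_0^2/9.
\]
Then $q(\psi)=t_0\|\psi\|^2$ on $\cE$, and the triangle inequality gives
$q(\psi)\ge(2\kappa_0/3)^2\|\psi\|^2$ on $\cE^\perp$. All the operators preserve
$\cE$ and $\cE^\perp$, so \eqref{gap} holds with $\kappa=\kappa_0^2/3$.
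\end{proof}

Extend $\varphi$ to matrices of positive determinant by $\varphi(tg)=\varphi(g)$
for $t>0$. By reduction theory, there is a fundamental domain $\fF$ for $\Gamma$
in $G$ that lies in finitely many $\SL_n(\Z)$-translates of a Siegel set.
Estimates of the following kind are known, see for example \cite{ko}, and we
include a short proof.

\begin{lemma}\label{cusp lemma}
\textup{(a)} There are $\rho_0,C_0>0$ such that, for every $g\in G$, the function
$Y\mapsto\varphi(g(I+Y))$ extends holomorphically to the complex matrices with
$|Y|\le\rho_0$, and is bounded there by $C_0$.

\textup{(b)} Let $\Omega\subset G$ be compact. There is $c>0$ such that
$\varphi$ and its left-invariant derivatives of order at most $2$ are
$\ll\exp(-c|h|^{1/(n-1)})$ on $h\Omega$, for all $h\in\fF$.
\end{lemma}

\begin{proof}
The cusp form $\varphi$ is bounded. On matrices of positive determinant it
satisfies $-\sum E_{ij}^2\varphi=\mu\varphi$, where the $E_{ij}$ act as
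left-invariant vector fields. So the functions in (a) are uniformly bounded
solutions, near $Y=0$, of a single elliptic equation with analytic coefficients.
The interior estimates for such an equation \cite[\S 7.5]{hormander} give (a).

The left-invariant derivatives of $\varphi$ are cuspidal, and satisfy (a) with
other constants. It is therefore enough to give the proof of (b) for $\varphi$.
Write $h=\gamma uak$. Here $\gamma$ lies in a finite subset of $\SL_n(\Z)$, the
matrix $u$ is upper triangular, unipotent and bounded, $k\in\SO(n)$, and
$a=\diag(a_1,\ldots,a_n)$ with $a_j/a_{j+1}\gg1$. Let $T=a_i/a_{i+1}$ be the
largest of these ratios. Since $\det a=1$, we have $|h|\ll T^{n-1}$.

Let $g\in uak\Omega$, and let $\mathfrak n$ be the space of matrices supported
in the upper right $i\times(n-i)$ block. The function
$Y\mapsto\varphi(\gamma(I+Y)g)$ on $\mathfrak n$ has period $N$ in each entry,
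and it has mean zero because $\varphi$ is cuspidal. For $Y,Y'\in\mathfrak n$,
\[
(I+Y+Y')g=(I+Y)g\,(I+g^{-1}Y'g),\qquad|g^{-1}Y'g|\ll|Y'|/T.
\]
By (a), our periodic function is holomorphic and bounded by $C_0$ on a tube
$|\operatorname{Im}Y|\le c_1T$. Its Fourier coefficient at the frequency
$l\ne0$ is therefore $\ll\exp(-c_2T|l|)$. Summing the Fourier series at $Y=0$
gives $\varphi(\gamma g)\ll\exp(-c_3T)$, which proves (b).
\end{proof}

\begin{lemma}\label{approx lemma}
Fix $A$. There is an integer $C_1$, depending only on $n$ and $A$, with the
following property. If $J\ge J_0(\Pi,A)$ and $R=J^{C_1}$, then some $c^0$ with
$\|c^0\|\le J^{O(1)}$ satisfies \eqref{approx}.
\end{lemma}

\begin{proof}
We first approximate $\varphi$ by the Poincar\'e series of a regular function.
Let $\chi_1(Y)$ be the multiple of $\chi(Y-I)$ whose integral over $G$ is $1$,
and let $\Omega$ be its support in $G$. Put
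\[
\fF_0:=\{h\in\fF:|h|\le J^n\},\qquad
\phi(Y):=\int_{\fF_0}\chi_1(h^{-1}Y)\,dh.
\]
On $\fF_0$ both $|h|$ and $|h^{-1}|$ are polynomial, and $\fF$ has finite
measure. So $\phi$ is regular. Since $G$ is unimodular,
\[
1-P_\phi(g)=\int_{\Gamma(\fF\setminus\fF_0)}\chi_1(h^{-1}g)\,dh.
\]
This function vanishes outside $\Gamma(\fF\setminus\fF_0)\Omega$, and its
left-invariant derivatives of order at most $2$ are bounded. Let
\[
F_*(Y):=\eta(\det Y)\,\varphi(Y)\,\phi(Y).
\]
Then $\varphi-P_{F_*}=\varphi\,(1-P_\phi)$, and Lemma~\ref{cusp lemma}(b) gives
\begin{equation}\label{first approx}
\|\varphi-P_{F_*}\|+\|\Delta(\varphi-P_{F_*})\|\ll\exp(-cJ^{n/(n-1)}).
\end{equation}
On the support of $F_*$, both $|Y|$ and $|Y^{-1}|$ are polynomial. By
Lemma~\ref{cusp lemma}(a), $\varphi$ is holomorphic and bounded on a ball of
radius $J^{-O(1)}$ about each point of this support. Cauchy's estimates show
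that $F_*$ is regular. For $J\ge J_0$, its constant depends only on $n$.

Choose $R=J^{C_1}$ so large that $F_*$ vanishes for $|Y|>R/4$, and that
\eqref{decay} holds for $F_*$ with $H=R$ and with $A+2$ in place of $A$.
Expanding in a Fourier series of period $R$ gives
\[
F_*=\sum_{\nu\in\Mat_n(\Z)}c^0_\nu F_\nu,\qquad
c^0_\nu:=R^{-n^2}\widehat{F_*}(\nu/R).
\]
The coefficients are polynomially bounded. Let $F_\dagger$ be the sum of the
terms with $|\nu|>R^2$. By \eqref{decay}, $F_\dagger$ and its partial
derivatives of order at most $2$ are $\ll2^{-(A+2)J}$. Also, $F_\dagger$
vanishes for $|Y|>R$.

For any $g\in G$, there are only $R^{O(1)}$ elements $\gamma\in\Gamma$ with
$|\gamma g|\le R$. This is because any two of them satisfy
$|\gamma_1\gamma_2^{-1}|=|(\gamma_1g)(\gamma_2g)^{-1}|\ll R^n$. The coefficients
of $\Delta$ are polynomials in the matrix entries. Hence $P_{F_\dagger}$ and
$\Delta P_{F_\dagger}$ are bounded by $R^{O(1)}2^{-(A+2)J}\le2^{-(A+1)J}$.
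Since $\Gamma\backslash G$ has finite volume and
$\psi_{c^0}=P_{F_*}-P_{F_\dagger}$, this estimate and \eqref{first approx} give
\eqref{approx}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ad} C.~Anderson and M.~D. Dahleh, \emph{Rapid computation of the
discrete Fourier transform}, SIAM J. Sci. Comput. \textbf{17} (1996), 913--919.

\bibitem{agg} A.~Ash, D.~Grayson, and P.~Green, \emph{Computations of cuspidal
cohomology of congruence subgroups of $\SL(3,\Z)$}, J. Number Theory \textbf{19}
(1984), 412--436.

\bibitem{agm} A.~Ash, P.~E. Gunnells, and M.~McConnell, \emph{Cohomology of
congruence subgroups of $\SL_4(\Z)$}, J. Number Theory \textbf{94} (2002),
181--212.

\bibitem{alrtv} E.~Assaf, W.~Ladd, G.~Rama, G.~Tornar\'ia, and J.~Voight,
\emph{A database of paramodular forms from quinary orthogonal modular forms},
arXiv:2308.09824.

\bibitem{blzz} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang, and X.~Zhu, \emph{Isolation
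of the cuspidal spectrum, with application to the Gan--Gross--Prasad
conjecture}, Ann. of Math. \textbf{194} (2021), 519--584.

\bibitem{bian} C.~Bian, \emph{Computing $\GL(3)$ automorphic forms}, Bull.
London Math. Soc. \textbf{42} (2010), 827--842.

\bibitem{booker} A.~R. Booker, \emph{Artin's conjecture, Turing's method, and
the Riemann hypothesis}, Experiment. Math. \textbf{15} (2006), 385--407.

\bibitem{bsv} A.~R. Booker, A.~Str\"ombergsson, and A.~Venkatesh,
\emph{Effective computation of Maass cusp forms}, Int. Math. Res. Not. (2006),
Art. ID 71281.

\bibitem{bg} A.~Borel and H.~Garland, \emph{Laplacian and the discrete spectrum
of an arithmetic group}, Amer. J. Math. \textbf{105} (1983), 309--335.

\bibitem{dr} A.~Dutt and V.~Rokhlin, \emph{Fast Fourier transforms for
nonequispaced data}, SIAM J. Sci. Comput. \textbf{14} (1993), 1368--1393.

\bibitem{ec} B.~Edixhoven and J.-M. Couveignes (eds.), \emph{Computational
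aspects of modular forms and Galois representations}, Ann. of Math. Stud.,
vol.~176, Princeton Univ. Press, 2011.

\bibitem{fkl} D.~W. Farmer, S.~Koutsoliotas, and S.~Lemurell, \emph{Maass forms
on $\GL(3)$ and $\GL(4)$}, Int. Math. Res. Not. (2014), 6276--6301.

\bibitem{gj} R.~Godement and H.~Jacquet, \emph{Zeta functions of simple
algebras}, Lecture Notes in Math., vol.~260, Springer, 1972.

\bibitem{harvey1} D.~Harvey, \emph{Counting points on hyperelliptic curves in
average polynomial time}, Ann. of Math. \textbf{179} (2014), 783--803.

\bibitem{harvey2} D.~Harvey, \emph{Computing zeta functions of arithmetic
schemes}, Proc. London Math. Soc. \textbf{111} (2015), 1379--1401.

\bibitem{hejhal} D.~A. Hejhal, \emph{On eigenfunctions of the Laplacian for
Hecke triangle groups}, Emerging applications of number theory, IMA Vol. Math.
Appl., vol.~109, Springer, 1999, pp.~291--315.

\bibitem{hiary} G.~A. Hiary, \emph{A fast amortized algorithm for computing
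quadratic Dirichlet $L$-functions}, arXiv preprint, 2016.

\bibitem{hormander} L.~H\"ormander, \emph{Linear partial differential
operators}, Springer, 1963.

\bibitem{humphries} P.~Humphries, \emph{Test vectors for nonarchimedean
Godement--Jacquet zeta integrals}, Bull. London Math. Soc. \textbf{53} (2021),
92--99.

\bibitem{jpss} H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~Shalika,
\emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann.
\textbf{256} (1981), 199--214.

\bibitem{js} H.~Jacquet and J.~Shalika, \emph{On Euler products and the
classification of automorphic forms II}, Amer. J. Math. \textbf{103} (1981),
777--815.

\bibitem{kim} H.~H. Kim, \emph{Functoriality for the exterior square of $\GL_4$
and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. \textbf{16} (2003),
139--183.

\bibitem{ko} B.~Kr\"otz and E.~Opdam, \emph{Analysis on the crown domain},
Geom. Funct. Anal. \textbf{18} (2008), 1326--1421.

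\bibitem{langlands} R.~P. Langlands, \emph{On the functional equations satisfied
by Eisenstein series}, Lecture Notes in Math., vol.~544, Springer, 1976.

\bibitem{lll} A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz,
\emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261}
(1982), 515--534.

\bibitem{lv} E.~Lindenstrauss and A.~Venkatesh, \emph{Existence and Weyl's law
for spherical cusp forms}, Geom. Funct. Anal. \textbf{17} (2007), 220--251.

\bibitem{mw} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de
$\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.

\bibitem{os} A.~M. Odlyzko and A.~Sch\"onhage, \emph{Fast algorithms for
multiple evaluations of the Riemann zeta function}, Trans. Amer. Math. Soc.
\textbf{309} (1988), 797--809.

\bibitem{pss} A.~Pitale, A.~Saha, and R.~Schmidt, \emph{Transfer of Siegel cusp
forms of degree $2$}, Mem. Amer. Math. Soc. \textbf{232} (2014), no.~1090.

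\bibitem{schmidt} R.~Schmidt, \emph{Packet structure and paramodular forms},
Trans. Amer. Math. Soc. \textbf{370} (2018), 3085--3112.

\bibitem{shalika} J.~A. Shalika, \emph{The multiplicity one theorem for
$\GL_n$}, Ann. of Math. \textbf{100} (1974), 171--193.

\bibitem{vishe} P.~Vishe, \emph{Rapid computation of $L$-functions for modular
forms}, arXiv:1108.4887.

\end{thebibliography}

\end{document}
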